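\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pt}{\partial_t}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\Mo}{\mathsf{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
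\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\|#1\|}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Large data scattering for NLKG]{Large data scattering for the three-dimensional defocusing Klein-Gordon equation below the mass-critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P25; Secondary 35B40, 35L71.}
\keywords{Nonlinear Klein-Gordon equation; Asymptotic completeness}

\begin{abstract}
We study large real-valued solutions of
\[
u_{tt}-\Delta u+u+|u|^{p-1}u=0
\]
in three space dimensions. Such solutions are known to scatter when $7/3\le p<5$. Below the mass-critical exponent $7/3$, scattering has been available only for small data. We prove that there is an absolute constant $p_0<7/3$ such that, for $p_0<p<7/3$, every solution with compactly supported data of finite energy scatters in the energy space. No smallness or symmetry is assumed. The missing pseudo-conformal law is replaced by an almost conservation law for the number of particles. We derive it from an interaction Morawetz inequality and a bilinear restriction estimate.
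\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the long-time behavior of large solutions to the defocusing Klein-Gordon equation
\begin{align}\label{NLKG}
\Pt^2u-\Delta u+u+|u|^{p-1}u=0,
\end{align}
where $u$ is a real function of $(t,x)\in\R\times\R^3$ and $1<p<5$. Free waves decay like $|t|^{-3/2}$. The nonlinearity is therefore of short range when $p>5/3$, and of long range otherwise \cite{Gl}. A second threshold is the mass-critical exponent $7/3$. It is the smallest power for which Strichartz estimates control the nonlinearity globally in time.

Let $\omega=\sqrt{1-\Delta}$, $\mh^s=H^s(\R^3)\oplus H^{s-1}(\R^3)$ and $\D u={}^t(u,\Pt u)$. We write $U(t)$ for the free Klein-Gordon group, which is unitary on $\mh^s$. A solution is said to scatter if there are $\Phi_\pm\in\mh^1$ with
\begin{align}\label{conv}
\lim_{t\to\pm\infty}\nr{U(-t)\D u(t)-\Phi_\pm}_{\mh^1}=0.
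\end{align}
The large data theory began with Morawetz and Strauss \cite{MS}. Its present state is summarized in the next proposition, due to Brenner \cite{Br} and Ginibre and Velo \cite{GV} for $p>7/3$, and to Cheng, Guo and Masaki \cite{CGM} for $p=7/3$. For lower dimensions see \cite{Na,KSV}.

\begin{prop}
If $7/3\le p<5$, then every solution of \eqref{NLKG} with data in $\mh^1$ scatters.
\end{prop}

For $p<7/3$ one works with localized data. Hayashi and Naumkin \cite{HN} constructed the scattering operator near $0$ in a weighted Sobolev space for $p>9/5$, and Sasaki \cite{Sa2} recently did so for $5/3<p\le9/5$. The weights in which the convergence \eqref{conv} holds were studied in \cite{Sa1,Sa2}. All these results concern small data.

For the defocusing Schr\"odinger equation no smallness is needed. Tsutsumi and Yajima \cite{TY} proved scattering in $L^2$ for all localized data in the whole short range, and \cite{BGTV} obtained convergence in $H^1$. These proofs rest on the pseudo-conformal law. Equation \eqref{NLKG} has no such law, and it does not even have a conserved mass. We know of no earlier scattering result for large data and $p<7/3$. The following theorem shows that large data scattering does not stop at the mass-critical exponent.

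\begin{theorem}\label{thm:main}
There is an absolute constant $p_0\in(2,7/3)$ with the following property. Let $p_0<p<7/3$, and let $\Phi\in\mh^1$ be real-valued and compactly supported. Then the solution of \eqref{NLKG} with $\D u(0)=\Phi$ belongs to $L^{p+1}(\R^{1+3})$ and scatters.
\end{theorem}

\begin{rem}
The exponent $p_0$ depends neither on the size nor on the support of $\Phi$. The theorem is thus not a perturbation of the case $p=7/3$, and the proof does not use that case.
\end{rem}

\begin{rem}
We have not computed $p_0$, and the value given by the proof is close to $7/3$. The remaining short range powers, and data without compact support, are not treated here.
\end{rem}

Let us outline the proof. Following Klainerman \cite{Kl}, we consider the energy on the hyperboloids $\tau=\sqrt{t^2-|x|^2}=\mathrm{const}$. It is the sum of a rest mass, a kinetic energy $K$ and a potential energy $V$. Its monotonicity gives only $\int(K+V)\,d\tau/\tau<\infty$. If the rest mass, that is, the number of particles, were conserved, we could subtract it and obtain $K+V\lesssim1/\tau$. Our key estimate (Lemma \ref{lem:main}) says roughly that
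\[
K+V\le\eta\ \text{ on }[\tau_0,2\tau_0]\quad\Longrightarrow\quad\text{the number of particles changes by }O(\eta^{1+\delta}).
\]
The difficulty is that $\eta$ is at first only logarithmically small in $\tau_0$, so no power of $\tau_0$ may be lost.

We cover space-time by maximal balls on which $u$ is almost a free wave. Let $\Pi_B$ be the energy of $u$ in the ball $B$, measured in the rest frame of $B$ and without the rest mass. Up to small losses, the proof has three ingredients.
\begin{enumerate}[(i)]
\item An interaction Morawetz inequality gives $\sum\Pi_B\lesssim\sqrt\eta$.
\item In each ball, slow waves change the number of particles by $O(\Pi_B^{(p+1)/2})$. Since $\Pi_B\lesssim\eta$ and $p>2$, these errors add up to $o(\eta)$.
\item Fast waves interact weakly with slow ones because they are transversal to them. By (i) again, a fast wave crosses only a few balls.
\end{enumerate}
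Interaction Morawetz inequalities come from the Schr\"odinger theory \cite{CKSTT,PV}. Our choice of their scale is in the spirit of Dodson \cite{Do}. We also use the dispersive bootstrap of \cite{MS}, the bilinear estimates of Tao \cite{Tao} and Candy \cite{Ca}, the dichotomy of Bourgain and Guth \cite{BG}, and the test function argument of \cite{TY}.

Section 2 contains the preliminaries and the statement of the key lemma. The Morawetz inequality is proved in Section 3, and the balls are constructed in Section 4. Section 5 gives the estimates on one ball, and Section 6 sums them. Theorem \ref{thm:main} is proved in Section 7.

\section{Preliminaries}
We write $p=7/3-\gamma$ with $0<\gamma\le\gamma_0$, and
\[
r=p+1,\quad r'=\frac rp,\quad \alpha=\frac{3(p-1)}2,\quad f(u)=|u|^{p-1}u,\quad F(u)=\frac{|u|^r}{r},\quad\Box=\Pt^2-\Delta.
\]
Points are denoted by $X=(t,x)$ and frequencies by $(\sigma,\xi)$. The norm of $L^q(\R^{1+3})$ is $\nr{\cdot}_q$. The constants $C$ and $\delta>0$ in exponents are absolute and may change from line to line. The number $\gamma_0$ is chosen after all of them. Implicit constants may depend on $p$ and $u$. When a length $T$ is under consideration, $A\la B$ means $A\lesssim T^{C\gamma}B$, and a quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$.

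Fix, in each dimension, a smooth radial $\varphi\ge 0$ equal to $1$ on the unit ball and supported in the ball of radius $2$. Put
\begin{gather*}
P_{\le\lambda}=\varphi(-i\nabla/\lambda),\quad P_{>\lambda}=1-P_{\le\lambda},\quad
\Mo_\rho=\varphi\big((-i\Pt+\omega)/\rho\big),\quad z[W]=W+i\omega^{-1}\Pt W,\\
\nr{W}_{X^s}=\sup_t\nr{\D W(t)}_{\mh^s}+\nr{(\Box+1)W}_{L^1H^{s-1}},\qquad
\nr{g}_*=\Big(\sum_q\nr{g}_{L^{r'}(q)}^r\Big)^{1/r},
\end{gather*}
where $q$ runs over a grid of unit cubes in $\R^{1+3}$. Note that $(\Pt+i\omega)z[W]=i\omega^{-1}(\Box+1)W$. By Duhamel's formula, an element of $X^s$ is a superposition of free waves truncated in time.

\begin{prop}\label{prop:lin}
\begin{enumerate}[(1)]
\item If $2/q+3/m=3/2$ and $2\le m\le6$, then $\nr{W}_{L^qL^m}\lesssim\nr{W}_{X^s}$ with $s=\frac52(\frac12-\frac1m)$.
\item For $\lambda\ge1$, $\nr{e^{it\omega}P_{\le\lambda}}_{L^1\to L^\infty}\lesssim\lambda^{5/2}|t|^{-3/2}$. Moreover $\nr{\omega^{-1}e^{it\omega}}_{L^{r'}\to L^r}\lesssim|t|^{-\beta_0}$, where $\beta_0r/2=1-3\gamma/4$.
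\item For $\rho\le1$, $\nr{(1-\Mo_\rho)z[W]}_r\lesssim\rho^{-C}\nr{(\Box+1)W}_*$.
\end{enumerate}
\end{prop}
\begin{proof}
Parts (1) and (2) are the standard Strichartz and dispersive estimates \cite{GV,MNO}. In (3), the function to be estimated is
\[
\int k(\rho(t-s))e^{-i(t-s)\omega}\omega^{-1}(\Box+1)W(s)\,ds,
\]
with $k$ bounded and rapidly decreasing. The kernel of $e^{-it\omega}\omega^{-1}$ decays exponentially outside the light cone. So (3) follows from (2) and Young's inequality.
\end{proof}

On a ball of radius $T$, (1) and H\"older's inequality give
\begin{align}\label{St}
\nr{W}_{L^r}\la\nr{W}_{X^{1/2}},\qquad\nr{W}_{L^pL^{2p}}\lesssim T^{\gamma/2}\nr{W}_{X^{5/6}}.
\end{align}
The operators that we use on such a ball have kernels which are negligible at distances $\gtrsim T$. We shall move cutoffs through them, enlarging the ball slightly, and we omit negligible errors from the formulas.

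\begin{prop}\label{prop:bil}
Let the space-time Fourier supports $\Sigma_j$ of $W_j$ satisfy $\mathrm{dist}(\Sigma_1,\pm\Sigma_2)\ge\rho$, where $\rho\le1$. If $\nr{W_1}_{X^1}\lesssim1$, then
\[
\nr{W_1W_2}_{5/3}\lesssim\rho^{-C}\nr{W_1}_4^{\delta}\nr{W_2}_{X^{1/2}}.
\]
\end{prop}
\begin{proof}
We use the following case of \cite[Theorem 1.8]{Ca}. Let two phases on balls of radius $2d$ in $\R^3$ have Hessians comparable to the identity and derivatives of order $m$ of size $O(d^{2-m})$, $3\le m\le15$. Suppose that the difference of their gradients has size $\sim\mathcal V\gtrsim d$. Then the product of two corresponding $L^2$-normalized waves, with frequencies in the concentric balls of radius $d$, is $O(d^{1/4}\mathcal V^{-3/8})$ in $L^{8/5}$.

Consider two free half-waves with frequencies in balls of radius $(\rho/\Lambda)^C$, which lie in $|\xi|\lesssim\Lambda$ at distance $\gtrsim\rho$ from each other. A Lorentz transformation makes the two centers opposite. The Hessians of $\bra\xi$ at the centers then coincide, and a linear change of variables turns them into the identity. Hence the product is $O((\Lambda/\rho)^C)$ in $L^{8/5}$.

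Let $\nr{W_2}_{X^{1/2}}=1$, and suppose first that both spatial frequencies are $\lesssim\Lambda$. Split each $W_j$ into its two half-waves. Their parts at distance $\gtrsim\rho$ from the mass shell are $O((\Lambda/\rho)^C)$ in $L^1L^2\cap L^\infty L^2$. Their other parts are superpositions of waves of the kind just considered, after a complex conjugation if needed. Using Bernstein's inequality for the former, we get $\nr{W_1W_2}_{8/5}\lesssim(\Lambda/\rho)^C$. Also $\nr{W_1W_2}_{20/11}\lesssim\nr{W_1}_4$. So $\nr{W_1W_2}_{5/3}\lesssim(\Lambda/\rho)^C\nr{W_1}_4^{1/3}$.

Frequencies above $\Lambda$ contribute $O(\Lambda^{-1/12})$, as one sees by placing $W_1$ in $L^{20/7}L^{15/4}$ and $W_2$ in $L^4L^3$. It remains to optimize in $\Lambda$.
\end{proof}

Since $p<3$, Equation \eqref{NLKG} is globally well-posed in $\mh^1$, and the integral identities below can be justified by approximation. We consider positive times. After a translation in time, $u$ is supported in $t-|x|\ge1$ from the initial time on. Write $X=\tau y$ with $y\in\mathbb H^3$, and put $v=\tau^{3/2}u$. For $\tau$ larger than the initial time,
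\begin{align}\label{eq:v}
v''+\Omega^2v+\tau^{-\alpha}f(v)=0,\qquad\Omega=\sqrt{1+\tau^{-2}A},\quad A=-\Delta_{\mathbb H^3}-\tfrac34\ge\tfrac14.
\end{align}
With norms taken in $L^2(\mathbb H^3)$, set
\[
K=\frac{\nr{A^{1/2}v}^2}{2\tau^2},\quad V=\tau^{-\alpha}\int F(v)\,dy,\quad E=\frac{\nr{v'}^2+\nr v^2}2+K+V.
\]
Then $E$ is finite and $E'=-(2K+\alpha V)/\tau$. In particular,
\begin{align}\label{E}
E\lesssim1,\qquad\int^\infty(K+V)\,\frac{d\tau}\tau<\infty.
\end{align}

Let $\mathsf s$ be a smooth odd function with $|\mathsf s|\le1$ and $\mathsf s(\sigma)=\sgn\sigma$ for $|\sigma|\ge1/2$. We cut off $v$ for bounded $\tau$ and define
\[
\tilde v=i\,\mathsf s(-i\partial_\tau)v,\qquad\Hi u=\tau^{-3/2}\tilde v,\qquad\cN(\chi)=\int\chi\,f(u)\,\Hi u\,dX.
\]
The operator $\Hi$ is a Lorentz invariant Hilbert transform, and $\cN$ measures the change in the number of particles. Fix a function $g$ increasing from $0$ to $1$ such that $g'$ is a Schwartz function, positive on $[-1,1]$, with spectrum in $[-10^{-10},10^{-10}]$.

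\begin{lem}\label{lem:main}
Let $I=[\tau_0/8,32\tau_0]$ and $\tau_0^{-1}\le\eta\le\eta_*\lesssim1$, with $\eta$ small. Assume that
\[
\frac1{\tau_0}\int_I(K+V)\,d\tau\le\eta,\qquad\sup_{\tau\in I}\int_\tau^{\tau+1}(K+V)\le\eta_*.
\]
Let $w(\tau)=w_0(\tau/\tau_0)g(\tau_1-\tau)$, where $w_0$ lies in a bounded subset of $C_c^\infty(1,4)$ and $\tau_1\in\R\cup\{\infty\}$. Then
\[
\sup_{[\tau_0/2,8\tau_0]}V\lesssim\eta^\delta,\qquad|\cN(w)|\lesssim\eta^\delta\eta_*.
\]
\end{lem}

The hypotheses of this lemma are in force in Sections 3--6. Fix absolute constants $0<c\ll c'\ll1$, to be specified in Section 6. A \emph{cell} is a Lorentz image of a Euclidean ball of radius $c\tau_0$ centered on the time axis. The \emph{enlarged cell} is the image of the concentric ball of radius $c'\tau_0$. The support of $u$ in $\{\tau_0/2\le\tau\le8\tau_0\}$ is covered by $O(\tau_0^2)$ cells, whose fixed dilates have bounded overlap.

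We always work in the frame of the cell, where $|x/t|\lesssim c'$. Cutting off the Cauchy data on a suitable time slice gives a global solution which equals $u$ on the enlarged cell. By \eqref{E}, the energies of these solutions add up to $O(1)$. We use them in place of $u$ whenever a global norm is taken. For $b\in\R^3$ put $D_b=\nabla+b\Pt$, and let $Z=D_{x/t}$. The fields $tZ$ are the Lorentz boosts. Hence
\begin{align}\label{hyp}
\sum_{\text{enlarged cells}}\int(|Zu|^2+F(u))\lesssim\tau_0\eta,\qquad\frac1T\int_B(|Zu|^2+F(u))\lesssim\eta_*
\end{align}
for every ball $B$ of radius $T\ge1$ in an enlarged cell.

\section{An interaction Morawetz inequality}
\begin{prop}\label{prop:Mor}
Fix a cell. Let $\zeta$ be an $\R^2$-valued free solution of energy $O(1)$, and put $\bu=(u,\zeta)$. Let $B_1,\dots,B_n$ be balls with bounded overlap in the concentric half of the enlarged cell. Suppose that their radii are comparable to a large number $T\le\tau_0$. Then
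\[
\sum_k\Big(\frac1T\int_{B_k}|\Pt\bu|^2\Big)\min_{b\in\R^3}\Big(\frac1T\int_{B_k}\big(|D_b\bu|^2+F(u)\big)\Big)\lesssim\mu+nT^{-3/2}.
\]
Here $\mu=\sqrt\eta+T/\tau_0$ if $\zeta=0$, and $\mu=1$ in general.
\end{prop}
\begin{proof}
(Step 1) The equation gives
\begin{align}\label{Lag}
\mathcal L:=\tfrac12\big(|\Pt\bu|^2-|\nabla\bu|^2-|\bu|^2\big)-F(u)=\tfrac14\Box|\bu|^2+\tfrac{p-1}2F(u).
\end{align}
The tensor
\[
\Theta^{00}=|\Pt\bu|^2-\mathcal L,\quad\Theta^{0j}=-\Pt\bu\cdot\partial_j\bu,\quad\Theta^{jk}=\partial_j\bu\cdot\partial_k\bu+\delta_{jk}\mathcal L
\]
is divergence free. For $R\ge T$, let a bar denote space-time convolution with $\kappa_R=R^{-4}\kappa(\cdot/R)$, where $\kappa$ is a multiple of $\bra X^{-10}$ with integral one. Note that $|\partial^\beta\kappa_R|\lesssim R^{-|\beta|}\kappa_R$. Let $e,\bp,S$ be the averages of $\Theta^{00},\Theta^{0j},\Theta^{jk}$. Put
\[
\rho=\overline{|\Pt\bu|^2},\quad\mathbf A^{jk}=\overline{\partial_j\bu\cdot\partial_k\bu},\quad m=\overline{|\bu|^2},\quad\bv=\bp/\rho.
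\]
By \eqref{Lag} and $|\Box m|\lesssim R^{-2}m$, we have $\rho\sim e$ and $\tr\mathbf A\le\min(e,\rho)$. So $|\bv|\le1$. Define
\[
\varsigma^2=R^{-4}+e^{-1}\big(\overline{|D_b\bu|^2}\big|_{b=\bv}+\overline F\,\big).
\]

Freeze $b=\bv(X)$. Each of
\[
\rho-e,\quad\bp-be,\quad S-b\otimes b\,e,\quad\mathbf A-b\otimes b\,e,\quad m-(1-|b|^2)e
\]
is the average of $O(|\partial\bu||D_b\bu|+F)$ plus a constant multiple of $\Box|\bu|^2$. Its derivatives of order $k$ at $X$ are therefore $O(R^{-k}e\varsigma)$. In particular $\partial^k\bv=O(R^{-k}\varsigma)$ for $k\ge1$. Put $\mathbf b=I-\bv\otimes\bv$. Since $\Pt^2e=\partial_j\partial_kS^{jk}$, we obtain
\begin{align}\label{boxm}
\Box m=-\partial_j\partial_k\big[(1-|\bv|^2)\mathbf b^{jk}e\big]+O(R^{-2}e\varsigma),\qquad eI-\mathbf A=e\mathbf b+O(e\varsigma).
\end{align}

(Step 2) Let $0\le\psi\le1$ be a cutoff at scale $\tau_0$, supported well inside the enlarged cell and equal to $1$ on its half. Subscripts $x,y$ denote evaluation at $(t,x),(t,y)$, and $\iint$ stands for integration against $\psi_x\psi_y\,dx\,dy$. With $a=\sqrt{R^2+|x-y|^2}$ and $\tilde\bp=\bp-ex/t$, define
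\[
\cM_R(t)=\iint\nabla a\cdot\tilde\bp_x\,e_y,\qquad
\cG_R(t)=\iint\Big(\nabla^2a:\mathbf N+\frac{\overline F_xe_y}a\Big),
\]
where $\mathbf N=\mathbf A_x\rho_y+\rho_x\mathbf A_y-\bp_x\otimes\bp_y-\bp_y\otimes\bp_x$. The matrix $\mathbf N$ is the average, in both $X$ and $Y$, of $(\mathbf n_j\cdot\mathbf n_k)_{jk}$ with
\[
\mathbf n_j=\partial_j\bu(X)\otimes\Pt\bu(Y)-\Pt\bu(X)\otimes\partial_j\bu(Y).
\]
So $\mathbf N\ge0$, and $\cG_{R'}\sim\cG_R$ for $R\le R'\le2R$. The eigenvalues of $\nabla^2a$ are $1/a$, $1/a$ and $R^2/a^3$. With $\Sigma=\varsigma_x+\varsigma_y+|\bv_x-\bv_y|$, it follows that
\begin{align}\label{Glow}
\iint R^2a^{-3}\Sigma^2e_xe_y\lesssim\cG_R+R^{-5}.
\end{align}

Let $b=x/t$ and $\tilde S=S-b\otimes\bp-\bp\otimes b+b\otimes b\,e$. The conservation laws give
\[
\Pt\tilde\bp^j=-\partial_k(b^k\tilde\bp^j+\tilde S^{jk})-\tilde\bp^j/t.
\]
We differentiate $\cM_R$, symmetrize in $x,y$, and use $|\nabla^2a\,(x-y)|\le R^2/a^2$. The result is
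\[
\cM_R'=\iint\nabla^2a:(S_xe_y-\bp_x\otimes\bp_y)+O\Big(\frac1{\tau_0}\int_{\mathrm{supp}\,\psi}(|\tilde\bp|+|\tilde S|)\,dx+\frac R{\tau_0^2}\Big).
\]
Both $\tilde\bp$ and $\tilde S$ are averages of $O(|\partial\bu||D_b\bu|)$ plus multiples of $\mathcal L$. If $\zeta=0$, let $h(t)^2$ be the integral of $|Zu|^2+F(u)$ over the time slice of the enlarged cell. Otherwise let $h=1$. Then the error is $O(\tau_0^{-1}(h^*+R/\tau_0+R^{-2}))$, where $h^*$ is the Hardy-Littlewood maximal function of $h$.

The main term equals
\[
\iint\nabla^2a:\Big(\tfrac12\mathbf N+\big(\tfrac{p-1}2\overline F+\tfrac14\Box m\big)_x(eI-\mathbf A)_y\Big).
\]
The matrix $eI-\mathbf A$ is non-negative and has two eigenvalues $\ge e/2$. Hence $\nabla^2a:(eI-\mathbf A)\ge e/2a$, and the terms without $\Box m$ are $\gtrsim\cG_R$.

In the term with $\Box m$ we insert \eqref{boxm} and integrate by parts twice. By symmetry we may then replace $1-|\bv_x|^2$ by $\sqrt{(1-|\bv_x|^2)(1-|\bv_y|^2)}$, at the cost of $O(|\bv_x-\bv_y|)$. With $\Psi=e\sqrt{1-|\bv|^2}\,\mathbf b$, this term becomes
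\[
-\frac14\iint\Psi_x^{jk}\Psi_y^{lm}\,\partial_j\partial_k\partial_l\partial_ma+O\Big(\iint R^{-2}a^{-1}\Sigma\,e_xe_y+\tau_0^{-1}R^{-2}\Big).
\]
The first integral, with its sign, is non-negative by Plancherel's theorem. Indeed, $\sqrt{R^2+|x|^2}$ is a positive multiple of $\int_0^\infty(1-e^{-s(R^2+|x|^2)})s^{-3/2}ds$, so its Fourier transform is negative away from $0$. In the error, the region $a\ge R^2$ contributes $O(R^{-4})$. For $a\le R^2$ we use
\[
R^{-2}a^{-1}\Sigma\le\varepsilon R^2a^{-3}\Sigma^2+C_\varepsilon R^{-4}
\]
and \eqref{Glow}. Thus, for some $c_0>0$,
\begin{align}\label{mono}
\cM_R'\ge c_0\cG_R-CR^{-4}-C\tau_0^{-1}(h^*+R/\tau_0+R^{-2}).
\end{align}

(Step 3) We claim that
\begin{align}\label{diff}
|\cM_R-\cM_{2R}|\lesssim(R\,\cG_R)^{1/2}+R^{-2}+R/\tau_0.
\end{align}
It suffices to bound $R\partial_R\cM_R$ in this way. When the derivative falls on $a$, we symmetrize and use $|R\partial_R\nabla a|\le R^2/a^2$. The claim then follows from the Cauchy-Schwarz inequality and \eqref{Glow}.

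For the kernel we have $R\partial_R\kappa_R=-\sum_\mu\partial_\mu k^\mu$ with $k^\mu=X^\mu\kappa_R$. The conservation laws give
\[
R\partial_R\overline{\Theta^{0\nu}}=-\partial_l\Xi^{l\nu},\qquad\Xi^{l\nu}=k^l*\Theta^{0\nu}-k^0*\Theta^{l\nu},\qquad\int|\Xi|\,dx\lesssim R.
\]
After integration by parts, the terms containing $x/t$ or $\nabla\psi$ are $O(R/\tau_0)$. What remains is
\[
\iint\partial_j\partial_la\,\big(\Xi_x^{lj}e_y-\Xi_x^{l0}\bp_y^j\big).
\]
Apart from terms with a factor $\mathcal L$, the expression $\Theta^{\mu j}(X)\Theta^{00}(Y)-\Theta^{\mu0}(X)\Theta^{0j}(Y)$ equals $\pm(\partial_\mu\bu(X)\otimes\Pt\bu(Y))\cdot\mathbf n_j$. The Cauchy-Schwarz inequality for the form $\nabla^2a$ bounds this part by $(R\,\cG_R)^{1/2}$. The part of $\mathcal L$ coming from $F$ obeys the same bound. The part coming from $\Box|\bu|^2$ is $O(R^{-2})$. This proves \eqref{diff}.

(Step 4) Let $R_1$ be the smallest number $2^jT\ge\tau_0^{2/5}$ with $j\ge0$. Work on a time interval of length $O(\tau_0)$ at whose ends $\psi$ vanishes. For $T\le R\le R_1$ put
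\[
\cM_R^+=\cM_R+\frac C{\tau_0}\int^t(h^*+R_1/\tau_0+T^{-2}).
\]
The added term does not depend on $R$. By \eqref{hyp} and the maximal theorem, it is $O(\mu+T^{-2})$. By \eqref{mono}, $(\cM_R^+)'\ge c_0\cG_R-CR^{-4}$. For a large constant $C_1$ define
\[
\mathcal A(R)=\sup\sum_k\big(\cM_R^+(t_k')-\cM_R^+(t_k)-C_1R^{-3/2}\big),
\]
where the supremum is over finite families of non-overlapping intervals $[t_k,t_k']$.

We show that $\mathcal A(R)\le\mathcal A(2R)$ if $2R\le R_1$. Extend each interval to the nearest times at which $c_0\cG_R\le CR^{-4}$, and merge those which overlap. This does not decrease the sum, because $\cM_R^+$ increases on the added parts. At the new endpoints \eqref{diff} gives $|\cM^+_R-\cM^+_{2R}|\lesssim R^{-3/2}$. For large $C_1$, this is paid for by the decrease of $C_1R^{-3/2}$.

At the top scale, $\cM^+_{R_1}$ decreases at a rate $O(R_1^{-4})$ at most. Therefore
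\[
\mathcal A(T)\le\mathcal A(R_1)\lesssim\mu+T^{-2}+\tau_0R_1^{-4}\lesssim\mu+T^{-2}.
\]
Hence the integral of $\cG_T$ over any $n$ disjoint intervals of length $T$ is $O(\mu+nT^{-3/2})$. Finally,
\[
\int_{B\times B}\sum_j|\mathbf n_j|^2\ge2\int_B|\Pt\bu|^2\cdot\min_b\int_B|D_b\bu|^2.
\]
Since $\kappa_T\gtrsim T^{-4}$ and $\nabla^2a\gtrsim T^{-1}$ at distances $O(T)$, the proposition follows.
\end{proof}

\section{Decomposition of space-time}
Let $C_0$ be a large absolute constant. A ball $B$ of radius $T$ is \emph{good} if $\nr u_{L^r(10^3B)}\le T^{-C_0\gamma}$. It is \emph{heavy} if the reverse inequality holds. All dilates below are assumed to lie in an enlarged cell, and $T$ is large.

\begin{prop}\label{prop:good}
\begin{enumerate}[(1)]
\item If $B$ is good, then
\[
\nr u_{L^pL^{2p}(100B)}\le T^{-\gamma},\qquad\nr u_{L^4(100B)}+\nr u_{L^\infty L^r(100B)}\lesssim T^{-\delta}.
\]
\item If $B$ is heavy, then $T^{-1}\int_{10^4B}u^2\ga1$ and $T^{-1}\int_{10^5B}(\Pt u)^2\ga1$.
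\end{enumerate}
\end{prop}
\begin{proof}
(1) Take a backward light cone $\mathcal C\subset10^3B$ with base at time $t_0$, which contains $100B$ at distance $\ge T$ from the base. On $\mathcal C$, $u$ is the sum of a free wave $u_0$ and the Duhamel integral of $-1_{\mathcal C}f(u)$. With norms over $\mathcal C$ and some $\theta>1/3$,
\[
\nr u_{L^2L^6}\lesssim1+\nr u_{L^pL^{2p}}^p,\qquad\nr u_{L^pL^{2p}}\la\nr u_{L^r}^\theta\nr u_{L^2L^6}^{1-\theta}.
\]
For large $C_0$, a continuity argument gives the first estimate and $\nr u_{L^2L^6}\lesssim1$.

Next we show that $u_0$ is dispersed. Cut off the original solution for bounded $\tau$, and let $G$ be the result of applying $\Box+1$ to it. On $\mathcal C$, $u_0$ is the retarded solution with source $1_{\{t<t_0\}}G$. The cutoff contributes $O(1)$ to $\nr G_1$. By \eqref{E}, the integral of $|u|^p$ over each hyperboloid is bounded. So the integral of $|G|$ over the last $s\ge1$ units of time in the past of a point near $\mathcal C$ is $O(s)$.

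Mollify $u_0$ at scale $1/\lambda$ with a compactly supported kernel. By Proposition \ref{prop:lin}(2), the result is $O(\lambda^C(t-t_0)^{-1/2})$ on $\mathcal C$ for $t\ge t_0+1$. The energy bounds the remainder by $\lambda^{-2/5}$ in $L^r_x$. Interpolating and optimizing, we find that the norm $m(t)$ of $u(t)$ in $L^r$ of the section of $\mathcal C$ satisfies
\[
m(t)\lesssim\bra{t-t_0}^{-\delta}+\int_{t_0}^t|t-s|^{-\beta_0}m(s)^p\,ds.
\]
Since $\beta_0r/2<1$, H\"older's inequality gives
\[
\int_{t_0}^t|t-s|^{-\beta_0}\bra{s-t_0}^{-\delta}m(s)^{p-1}ds\la\bra{t-t_0}^{-\delta}\nr m_{L^r_t}^{p-1}.
\]
The last factor is small, so $m(t)\lesssim\bra{t-t_0}^{-\delta}$. The $L^4$ bound follows from $\nr u_4^2\le\nr u_{L^2L^6}\nr u_{L^\infty L^3}$.

(2) Suppose that $T^{-1}\int_{10^4B}u^2\le\varepsilon^2$. Then there is a time slab of unit thickness below $10^3B$, across the cone of dependence of $10^3B$, on which $u$ is $O(\varepsilon)$ in $L^2$. By interpolation with the energy, $u$ is $O(\varepsilon^{1/2})$ in $L^2H^{1/2}$ on a slightly smaller part of the slab. Let $\chi(t)$ increase from $0$ to $1$ across the slab. Then
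\[
(\Box+1)(\chi u)=-\chi f(u)+2\Pt(\chi'u)-\chi''u.
\]
Proposition \ref{prop:lin} gives $\nr{\chi u}_{L^r}\la\varepsilon^{1/2}+\nr{\chi u}_{L^r}^p$ on the cone. If $\varepsilon\le T^{-C\gamma}$ with $C$ large, a continuity argument shows that $B$ is not heavy. The second bound follows from the first by integrating \eqref{Lag} against a cutoff.
\end{proof}

On the concentric quarter of an enlarged cell, let $T(X)$ be the largest radius $\le c\tau_0$ of a good ball centered at $X$. This function is $10^{-3}$-Lipschitz. If $T(X)<c\tau_0$, that ball is also heavy.

We have $T(X)\ge\eta^{-1/4}$. Indeed, for a heavy ball of radius $T=\eta^{-1/4}$, Propositions \ref{prop:Mor} and \ref{prop:good}(2) would give $T^{-1}\la\sqrt\eta+T/\tau_0+T^{-3/2}$, which is false.

Let $\cQ$ be a Whitney covering by balls of radius $T(X)$, where $X$ is the center. Let $\cB$ be a Whitney covering by balls of radius $\min(T(X),\tau_0\sqrt\eta)$, with a subordinate partition of unity $\chi_B$. All these balls are good. For $B\in\cB$ of radius $T$, put
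\[
E_B=\frac1T\int_{10^5B}\big(|\partial u|^2+u^2+F(u)\big),\qquad
\Pi_B=\frac1T\int_{10^5B}\big(|D_{b_B}u|^2+F(u)\big)+\frac{E_B}{T^2}.
\]
If $T<\tau_0\sqrt\eta$, the velocity $b_B$ is chosen to minimize $\Pi_B$. Otherwise it is the value of $x/t$ at the center. We write $B\sim T$ if the radius of $B$ lies in $[T,2T)$. Sums over balls include all cells unless we say otherwise.

\begin{prop}\label{prop:count}
\begin{enumerate}[(1)]
\item The number of balls $\sim T$ in $\cQ\cup\cB$ is $O(T^8)$. In one cell, the number of such balls in $\cQ$ is $\la T$.
\item $\Pi_B\lesssim\eta_*$ and $\sum_{B\sim T}\Pi_B\la\sqrt\eta$.
\item Let $\delta>0$ be any absolute constant. If $\Pi_B\le T^{-\delta}$, then $1-|b_B|^2\ga1$. If $\eta_*\le T^{-\delta}$, then $|b_B|\lesssim c'$.
\end{enumerate}
\end{prop}
\begin{proof}
A heavy ball carries energy $\ga1$. So the number of cells containing a heavy ball $\sim T$ is $\la1$. Apply Proposition \ref{prop:Mor} with $\zeta=0$ to the balls $10^5B$, where $B$ runs over the heavy balls $\sim T$ of one covering in one cell. The first factor of each term is $\ga1$, and the second is $\ga T^{-1}$. Hence $nT^{-3/2}$ can be absorbed by the left-hand side. This proves (1) and the second part of (2) for heavy balls.

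The other balls have radius $c\tau_0$ or $\tau_0\sqrt\eta\ge\sqrt{\tau_0}$. For them the same claims follow from \eqref{hyp} and a count of volumes. The bound $\Pi_B\lesssim\eta_*$ follows from \eqref{hyp} and $T\le\tau_0\sqrt\eta$.

Only heavy balls need to be considered in (3). Integrating \eqref{Lag} against a cutoff $\chi$ equal to $1$ on $10^4B$ gives
\[
(1-|b_B|^2)\int\chi(\Pt u)^2\ge\int\chi u^2-CT\,\Pi_B^{1/2}.
\]
This proves the first claim. If $b$ is the value of $x/t$ at the center, then $|b_B-b|^2\la\eta_*$, which proves the second.
\end{proof}

\section{Estimates on one ball}
Let $B\in\cB$ have radius $T$, and write $\Pi=\Pi_B$ and $b=b_B$. Put $\su=\tilde\chi u$, where the cutoff $\tilde\chi$ equals $1$ on $20B$ and is supported in $25B$. By Proposition \ref{prop:good}(1) and \eqref{St},
\begin{align}\label{su}
\nr\su_{X^1}\lesssim E_B^{1/2},\qquad\nr\su_4+\nr{(\Box+1)\su}_*\lesssim T^{-\delta}.
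\end{align}
The same construction and bounds apply to balls of $\cQ$.

If $\chi$ is supported in $B$, we may replace $u$ by $\su$ in $\cN(\chi)$. We may also multiply $\Hi$ on both sides by a cutoff at scale $\tau_0$. Then $\Hi$ is antisymmetric and bounded on $L^r$. On functions with spectrum in $\{\sigma^2-|\xi|^2\ge1/2\}$ it acts as $i\sgn\sigma$, up to negligible errors. This is because the restriction of such a function to a ray has frequencies of size at least $1/\sqrt2$.

The first estimate is crude, but it makes no use of a rest frame.

\begin{prop}\label{prop:hot}
There is an absolute constant $\nu>0$, which can be taken arbitrarily small, with the following property. If $\chi$ is bounded and supported in $B$, and $|\partial\chi|\lesssim T^{-\nu}$, then $|\cN(\chi)|\lesssim T^{-\nu/4}$.
\end{prop}
\begin{proof}
Put $\Lambda=T^\nu$, $\rho=T^{-2\nu}$ and $\ell=T^{\nu/2}$. Decompose $\Mo_\rho P_{\le\Lambda}z[\su]$ smoothly into pieces $z_\theta$ whose spatial frequencies lie in cubes of side $\sim\rho$ centered at $\xi_\theta$. Let $z=\sum z_\theta$. By Proposition \ref{prop:lin} and \eqref{su}, the functions $\su-\Re z$ and $\Hi\su-\Im z$ are $\la T^{-\nu/2}$ in $L^r(2B)$, provided $\nu$ is small.

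It therefore suffices to estimate $\int\chi N(z)$, where $N(z)=\Im z\,f(\Re z)$. At a cost $\la\ell T^{-\nu}$, we may replace $N(z)(t,x)$ by its mean over $[t,t+\ell]\times\{x\}$.

Put $m_\theta(t,x)=\sup_{0\le s\le\ell}|z_\theta(t+s,x)|$ and
\begin{gather*}
m=\max_\theta m_\theta,\qquad m_1=\int_0^\ell\max_\theta\big|(\Pt+i\bra{\xi_\theta})z_\theta(t+s,x)\big|\,ds,\\
m_2=\max_{|\xi_\theta-\xi_{\theta'}|\ge100\rho}(m_\theta m_{\theta'})^{1/2}.
\end{gather*}
The Strichartz estimate and orthogonality in $\theta$ give $\nr{m_1}_{10/3}\lesssim\ell\rho$ and $\nr m_{10/3}\lesssim1$. We apply Proposition \ref{prop:bil} to time translates of $z_\theta,z_{\theta'}$ and their time derivatives. With the Sobolev inequality in $s$, this gives $\nr{m_2}_{10/3}\lesssim(\Lambda/\rho)^CT^{-\delta}$.

At a given point choose $\theta$ with $m_\theta=m$. Let $z_*=O(m)$ be the sum, at this point, of the $z_{\theta'}$ with $|\xi_\theta-\xi_{\theta'}|<100\rho$. For $0\le s\le\ell$,
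\[
z(t+s,x)=e^{-is\bra{\xi_\theta}}z_*+O\big(m_1+\ell\rho m+(\Lambda/\rho)^3m_2\big).
\]
Now $N(e^{-is\bra{\xi_\theta}}z_*)=\bra{\xi_\theta}^{-1}\partial_sF(\Re e^{-is\bra{\xi_\theta}}z_*)$, so its mean is $O(m^r/\ell)$. For small $\nu$, H\"older's inequality bounds all errors by $T^{C\gamma-\nu/2}$.
\end{proof}

In the rest of this section we assume $1-|b|^2\ga1$. Let $(s,x')$ be Lorentz coordinates in which the velocity $b$ is at rest, with dual variables $(\sigma',\xi')$. The change of coordinates and its inverse have norm $\la1$. The fields $D_b$ span the same space as $\nabla_{x'}$. For $h=(k\pi,h')$ in the group $\mathbb G=\pi\mathbb Z\times\R^3$, define
\[
\mathsf t_hW(X)=(-1)^kW(X+h),\qquad\sd_h=\mathsf t_h-1.
\]
Since $f$ is odd, it commutes with $\mathsf t_h$.

For a smooth symbol $m$ supported near $0$, let $[m]$ be the multiplier $\sum_{j\text{ odd}}m(\sigma'-j,\xi')$. It has the form $\int_{\mathbb G}\check m(h)\mathsf t_h\,dh$ with $\check m$ rapidly decreasing. Put
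\[
P_\epsilon=[\varphi(\cdot/\epsilon)],\qquad\mathcal S=[i\sigma'\varphi(\cdot/300\epsilon)],\qquad\cT=\partial_s-\mathcal S,
\]
where $\epsilon\le10^{-4}$ is an absolute constant. Thus $P_\epsilon$ localizes near the \emph{lattice} $\{(j,0):j\text{ odd}\}$, and $\cT$ has symbol $ij$ near $(j,0)$. Both $1-P_\epsilon$ and $\mathcal S$ are superpositions of the differences $\sd_h$.

\begin{prop}\label{prop:diff}
We have
\[
\nr{\sd_h\su}_{X^1}\la\bra h\Pi^{1/2},\qquad\sup_q\nr\su_{L^r(q)}\la\Pi^{1/2},\qquad\nr{(1-P_\epsilon)f(\su)}_*\la\Pi^{p/2}.
\]
\end{prop}
\begin{proof}
The symbol of $\sd_h$ is bounded. It is also $O(\bra h)$ times the distance to $(\pm1,0)$. By Plancherel's theorem,
\[
\nr{\sd_hW}_{H^1(\R^4)}\la\bra h\big(\nr{D_bW}_2+\nr{(\Box+1)W}_{H^{-1}(\R^4)}\big).
\]
Take for $W$ a cutoff of $u$ equal to $u$ on $50B$. The right-hand side is $\la\bra h(T\Pi)^{1/2}$, because $\nr{f(u)}_{L^{r'}}^2\le\nr u_{L^r}^r\lesssim T\Pi$ on $100B$. If the translation by $h$ has length at most $T$, the Leibniz rule and Proposition \ref{prop:good}(1) now give
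\[
\nr{(\Box+1)\sd_h\su}_{L^1L^2}\lesssim T^{-\gamma}\nr{\sd_h\su}_{L^pL^{2p}}+T^{C\gamma}\bra h\Pi^{1/2}.
\]
The first term is absorbed by \eqref{St}. For longer translations we use \eqref{su} and $E_B\le T^2\Pi$.

Since $r<4$, finitely supported functions on $\mathbb Z^4$ satisfy $\nr\phi_{\ell^\infty}\lesssim\nr{\nabla\phi}_{\ell^r}$. Apply this to $h\mapsto\mathsf t_h\su(X)$ on $\pi\mathbb Z\times\mathbb Z^3$ and integrate in $X$. This gives the second estimate. The third follows from the first two, since $|\sd_hf(\su)|\lesssim(|\su|+|\mathsf t_h\su|)^{p-1}|\sd_h\su|$.
\end{proof}

The next proposition is a chain rule with a remainder of high order.

\begin{prop}\label{prop:chain}
Let $\su_0=P_\epsilon\su$ and $\su_1=P_{40\epsilon}\su$. Then
\begin{align}\label{chain1}
(1-P_{10\epsilon})f(\su_0)\quad\text{and}\quad f'(\su_0)\cT\su_0-\cT f(\su_0)
\end{align}
are $\la\Pi^{p/2}$ in $L^{r'}\cap L^1L^2$. If $\chi$ is bounded and has spectrum in the $\epsilon$-ball, then
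\begin{align}\label{chain2}
\Big|\int\chi f(\su_1)\cT\su_1\Big|\la\Pi^{r/2}.
\end{align}
\end{prop}
\begin{proof}
Fix $X$. The function $h\mapsto\sd_h\su_1(X)$ has spectrum in the $80\epsilon$-ball of the dual group and vanishes at $h=0$. On the spectra of its powers up to the third, $\mathcal S$ acts as a derivation. So $\mathcal S$ annihilates its powers of order $0$, $2$ and $3$ at $h=0$. Taylor's formula for $F\in C^{3,p-2}$ gives, with $m$ the symbol defining $\mathcal S$,
\[
\int_{\mathbb G}\check m(h)F(\su_1(X+h))\,dh=f(\su_1)\mathcal S\su_1+O\Big(\int_{\mathbb G}|\check m(h)||\sd_h\su_1|^r\,dh\Big).
\]
Against $\chi$, the left-hand side acts as $\partial_sF(\su_1)$. This proves \eqref{chain2}, by Proposition \ref{prop:diff} and \eqref{St}.

In the same way, Taylor's formula for $f\in C^{2,p-2}$ bounds both functions in \eqref{chain1} by superpositions of $|\sd_h\su_0|^p$. For the first one, note that $1-P_{10\epsilon}$ annihilates all the Taylor terms.
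\end{proof}

Put $\zeta_0=\su-\su_0$ and
\[
\sa=\nr\su_{L^r(3B)}+\Pi^{1/2},\quad\sz=\nr{\zeta_0}_{L^r(3B)}+\Pi^{p/2},\quad\sbb=\nr{\su\zeta_0}_{L^{r/2}(3B)}+\Pi^{1/2}\sz.
\]
Then $\sz\la\Pi^{1/2}\le\sa$ and $\sz^2\la\sbb\la\sa\sz$. H\"older's inequality gives $\nr{f(\su)-f(\su_0)}_{L^{r'}(3B)}\la\sa^{p-2}\sbb$. By \eqref{chain1},
\begin{align}\label{source}
\nr{(1-P_{10\epsilon})f(\su)}_{L^{r'}(2B)}\la\sa^{p-2}\sbb+\Pi^{p/2}.
\end{align}

\begin{prop}\label{prop:cold}
Let $\epsilon=10^{-9}$ and $\chi=\chi_0\,g((\tau_1-\tau)/\ell)$, where $\chi_0$ is supported in $B$ and $|\partial^\beta\chi_0|\lesssim T^{-|\beta|}$. Assume either that $\ell=T^\nu$, or that $\ell=1$ and $|b|\le1/2$. Then
\[
|\cN(\chi)|\la\Pi^{r/2}+\sa\,\sz^{4-p}\,\sbb^{p-2}+\Pi^{(p-1)/2}\,\mathsf j_B(\ell),
\]
where $\mathsf j_B(\ell)=\int_{3B}\bra{(\tau-\tau_1)/\ell}^{-100}|u|^r$.
\end{prop}
\begin{proof}
By non-stationary phase, $\chi$ has spectrum in the $\epsilon$-ball, up to a negligible error. Let $\zeta_1=\su-\su_1=(1-P_{40\epsilon})\zeta_0$. This is a superposition of the $\mathsf t_h\zeta_0$, and $\mathsf t_h\su-\su_0$ is a superposition of differences. Hence, on $2B$,
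\[
\nr{\zeta_1}_r+\nr{\Hi\zeta_1}_r\la\sz,\qquad\nr{\su_0\zeta_0}_{r/2}+\nr{\su_0\zeta_1}_{r/2}\la\sbb.
\]
Note also that $P_{10\epsilon}(\chi\zeta_1)=0$ and $\sz\,\sa^{p-2}\sbb\la\sa\,\sz^{4-p}\sbb^{p-2}$. We split
\[
\cN(\chi)=\int\chi f(\su)\Hi\zeta_1+\int\chi f(\su)(\Hi-\cT)\su_1+\int\chi f(\su)\cT\su_1=:N_1+N_2+N_3.
\]

In $N_1$, the part $P_{10\epsilon}f(\su)$ contributes nothing. Indeed, we can move $\Hi$ onto $\chi P_{10\epsilon}f(\su)$, where it preserves the spectrum. So \eqref{source} gives $|N_1|\la\sz\,\sa^{p-2}\sbb+\Pi^{r/2}$.

The symbol of $\Hi-\cT$ is $i(\sgn j-j)$ near $(j,0)$, and it vanishes near $(\pm1,0)$. On $3B$ we therefore have $(\Hi-\cT)\su_1=\mathcal K*f(\su)$, where $\mathcal K$ has symbol
\[
\sum_{j\text{ odd}}\frac{i(j-\sgn j)}{1+|\xi'|^2-\sigma'^2}\,\varphi\Big(\frac{(\sigma'-j,\xi')}{40\epsilon}\Big).
\]
The kernel $\mathcal K$ is odd and rapidly decreasing. It is bounded because $\sum_{j\text{ odd}}e^{ijs}/j$ is bounded. Thus
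\[
N_2=\frac12\iint\big(\chi(X)-\chi(Y)\big)\mathcal K(X-Y)f(\su(X))f(\su(Y)).
\]
By Proposition \ref{prop:diff}, $\nr{f(\su)}_{L^1(q)}^2\la\Pi^{(p-1)/2}\int_q|\su|^r$. Since $T^{-1}\int|\su|^r\lesssim\Pi$, we get $|N_2|\la\Pi^{(p-1)/2}(\Pi+\mathsf j_B(\ell))$. The same formula for $\Hi-\cT$, together with Proposition \ref{prop:diff}, shows that on $2B$
\[
\nr{\cT\su_1}_r\la\sa,\qquad\nr{\cT(\su_1-\su_0)}_r\la\sz.
\]

For $N_3$ we use
\[
f(\su)=f(\su_1)+f'(\su_0)\zeta_1+O\big((|\zeta_0|+|\zeta_1|)^2(|\su_0|+|\zeta_0|+|\zeta_1|)^{p-2}\big).
\]
The first term is handled by \eqref{chain2}. The remainder contributes $\la\sa\,\sz^{4-p}\sbb^{p-2}$. In the middle term we replace $\cT\su_1$ by $\cT\su_0$, at a cost $\la\sz\,\sa^{p-2}\sbb$. By \eqref{chain1} we then replace $f'(\su_0)\cT\su_0$ by $\cT f(\su_0)$, at a cost $\la\Pi^{r/2}$. We are left with
\[
\int\chi\zeta_1\,\cT f(\su_0)=-\int\cT(\chi\zeta_1)\,(1-P_{10\epsilon})f(\su_0).
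\]
The first factor is $\la\Pi^{1/2}$ in $L^\infty L^2$. The second is $\la\Pi^{p/2}$ in $L^1L^2$.
\end{proof}

\section{Almost conservation of the number of particles}
\begin{proof}[Proof of Lemma \ref{lem:main}]
Using a partition of unity for the cells and the functions $\chi_B$, write $\cN(w)=\sum_B\cN_B$. Here $\cN_B=\cN(\chi_0\,g(\tau_1-\tau))$, with $\chi_0$ as in Proposition \ref{prop:cold}. By Proposition \ref{prop:count}(1), negligible errors add up to $O(\eta^N)$ for every $N$.

(Step 1) We first show that, for every $T$,
\begin{align}\label{large}
\sum_{B\sim T}|\cN_B|\lesssim T^{-\delta}.
\end{align}
Replacing $g(\tau_1-\tau)$ by $g((\tau_1-\tau)/T^\nu)$ changes $\cN_B$ by $O(\mathsf j_B(T^\nu)^{p/r}\nr\su_r)$. This is $O(T^{-50})$ unless $4B$ meets the hyperboloid $\tau=\tau_1$. Interpolation between \eqref{E} and the $L^4$ bound in \eqref{su} shows that it is $O(T^{-\delta})$ if $\nu$ is small. It is also $\la E_B^{r/2}$, hence $O(T^{-\delta}E_B)$. The energies $E_B$ of the balls $B\sim T$ near one hyperboloid add up to $O(1)$. Therefore
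\begin{align}\label{bdry}
\sum_{B\sim T}\mathsf j_B(T^\nu)\lesssim\sum_{B\sim T}\mathsf j_B(T^\nu)^{p/r}\nr\su_r\lesssim T^{-\delta}.
\end{align}

If $\Pi_B\ge T^{-\nu/8}$, Proposition \ref{prop:hot} bounds the modified $\cN_B$ by $T^{-\nu/8}\Pi_B$. Otherwise Proposition \ref{prop:cold} applies, by Proposition \ref{prop:count}(3). Splitting $\su$ at $P_{\epsilon/10}$ and using Proposition \ref{prop:bil}, we get
\[
\sbb\la T^{-\delta}\Pi_B^{1/2}+\Pi_B.
\]
So the modified $\cN_B$ is $O(T^{-\delta}\Pi_B+T^{C\gamma}\mathsf j_B(T^\nu))$. Now \eqref{large} follows from Proposition \ref{prop:count}(2).

All radii are at least $\eta^{-1/4}$. By \eqref{bdry}, the integral of $V$ over a unit interval is $O(\eta^\delta)$. By \eqref{E} and interpolation, $V$ is uniformly H\"older continuous. This proves the first assertion of the lemma.

By \eqref{large}, $|\cN(w)|\lesssim\eta^{2\delta_1}$ for an absolute $\delta_1>0$. We may thus assume $\eta_*\le\eta^{\delta_1}$. Again by \eqref{large}, the balls of radius $\ge T_0:=\eta^{-C}$ contribute $O(\eta^2)$ if $C$ is large. It remains to treat the smaller balls.

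(Step 2) Let $\delta_2>0$ be a small absolute constant, and fix an integer $J\ge2+1/\delta_2$. The conditions on $\delta_2$ below do not involve $J$. For $1\le j\le J$ put
\[
\lambda_j=10^{-6j-6},\quad\epsilon_j=10^3\lambda_j,\quad T_1=T_0^3,\quad L_j=T_j^{C_2},\quad T_{j+1}=L_j^3,
\]
where $C_2$ is a large absolute constant. We choose $c'\ll\lambda_J$ and $c\ll c'/J$. From now on $\la$ refers to the length $T_J$, so it hides a factor $\eta^{-C\gamma}$.

For the balls $B\in\cB$ of radius $\lesssim T_J$, Proposition \ref{prop:count} gives $|b_B|\lesssim c'$ and
\begin{align}\label{e}
\sum\Pi_B^{r/2}\la\eta_*^{(p-1)/2}\eta^{1/2}\le\eta^{1/7}\eta_*.
\end{align}
If $\lambda\ge\lambda_J/10$ is a small constant, then $\Mo_\lambda P_{>\lambda}P_{\lambda/100}=0$ in the frame of any such ball. By Proposition \ref{prop:diff},
\begin{align}\label{fast}
\nr{\Mo_\lambda P_{>\lambda}z[\su]}_{L^r(4B)}\la\Pi_B^{1/2}.
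\end{align}

Let $\cQ_j$ consist of the balls of $\cQ$ with radius at most $T_j$ whose centers are within $10^6jc\tau_0$ of the center of their cell. Define
\[
\nr W_{Y_j}^2=\sum_{Q\in\cQ_j}\Big(\nr W_{L^r(10Q)}^2+\eta^{-2\delta_2}\nr{uW}_{L^{r/2}(10Q)}^2\Big).
\]
We claim that in each cell, and for $j\le J$,
\begin{align}\label{Kato}
\nr{e^{-it\omega}\phi}_{Y_j}\la\nr\phi_{H^{1/2}}\qquad\text{if }\widehat\phi\text{ is supported in }|\xi|\ge\lambda:=\lambda_J.
\end{align}

Normalize $\phi$, and put $\zeta=\omega^{-1/2}e^{-it\omega}\phi$. For $Q$ of radius $T$ let $n_Q=T^{-1}\int_{30Q}(|\partial\zeta|^2+|\zeta|^2)$. We first show that $\sum n_Q\la1$. There are only $O(1)$ balls which are not heavy. For a heavy $Q$ and any $b$, we have
\[
\frac1T\int_{10^5Q}\big(|D_bu|^2+|D_b\zeta|^2\big)+T^{-2}\ga n_Q.
\]
If $|b|\ge\lambda/100$, the term with $u$ is $\ga1$ by \eqref{hyp} and Proposition \ref{prop:good}(2). If $|b|<\lambda/100$, then $|\xi+b\sigma|\gtrsim\bra\xi$ near the spectrum of $\zeta$, and we apply Plancherel's theorem to a cutoff of $\zeta$. Propositions \ref{prop:Mor} and \ref{prop:count}(1), applied to each dyadic size, now give $\sum n_Q\la1$.

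On $10Q$, the wave $e^{-it\omega}\phi$ agrees with $W_2=\omega^{1/2}P_{>\lambda/2}(\tilde\chi\zeta)$, and $\nr{W_2}_{X^{1/2}}^2\lesssim n_Q$. This gives the bound for the $L^r$ norms. With $\su$ the cutoff of $u$ to $Q$, write $\su$ as the real part of
\[
\Mo_{\lambda/10}P_{\le\lambda/10}z[\su]+\Mo_{\lambda/10}P_{>\lambda/10}z[\su]+(1-\Mo_{\lambda/10})z[\su].
\]
By Proposition \ref{prop:bil} and \eqref{su}, the product of the first term with $W_2$ is $\la T^{-\delta}n_Q^{1/2}$ in $L^{r/2}(10Q)$. The second term is $O(\eta^\delta)$ in $L^r(10Q)$, by \eqref{fast} and \eqref{e}. The third is $O(T^{-\delta})$ in $L^r$, by Proposition \ref{prop:lin}(3). Since $T\ge\eta^{-1/4}$, this proves \eqref{Kato}.

(Step 3) In each cell let $\psi_j$ be a cutoff at scale $\tau_0$ which equals $1$ within $(10^6j+100)c\tau_0$ of the center and vanishes beyond $(10^6j+200)c\tau_0$. The fast part of the solution is
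\[
z_j=\Mo_{\lambda_j}P_{>\lambda_j}z[\psi_ju].
\]
Let $y_j$ be the $\ell^2$ sum over the cells of $\nr{z_j}_{Y_j}$.

Suppose that $B\in\cB$ meets some $Q\in\cQ_j$, and define $\sa_B,\sz_B,\sbb_B$ with $\epsilon=\epsilon_j$. Since $1-P_{\epsilon_j}$ annihilates the range of $\Mo_{\lambda_j}P_{\le\lambda_j}$, we have on $3B$
\[
\zeta_0=\Re(1-P_{\epsilon_j})z_j+\Re(1-\Mo_{\lambda_j})z[\zeta_0].
\]
The last term is $\la\Pi_B^{p/2}$ in $L^r(3B)$, by Propositions \ref{prop:lin}(3) and \ref{prop:diff}. Hence
\begin{align*}
\sz_B&\la\nr{z_j}_{L^r(4B)}+\Pi_B^{p/2},\\
\sbb_B&\la\nr{uz_j}_{L^{r/2}(4B)}+\Pi_B^{1/2}\nr{z_j}_{L^r(4B)}+\sa_B\Pi_B^{p/2}.
\end{align*}
Let $\sa_Q,\sz_Q,\sbb_Q$ be the $\ell^r$, $\ell^r$ and $\ell^{r/2}$ sums of these quantities over the $B$ which meet $Q$. H\"older's inequality and \eqref{e} give
\begin{align}\label{abz}
\sa_Q\la1,\qquad\sum_{Q\in\cQ_j}\big(\sz_Q^2+\eta^{-2\delta_2}\sbb_Q^2\big)\la y_j^2+\eta_*.
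\end{align}

We shall prove that
\begin{align}\label{loop}
y_j\la\eta_*^{1/2}+\eta^{\delta_2}y_{j+1}\qquad(j<J).
\end{align}
Duhamel's formula reads
\[
z_j(t)=i\int k(t-s)e^{-i(t-s)\omega}\omega^{-1}P_{>\lambda_j}\big([\Box,\psi_j]u-\psi_jf(u)\big)(s)\,ds,
\]
where $k$ is the Heaviside function smoothed by the multiplier $\varphi(\sigma/\lambda_j)$. We treat three contributions.

\emph{The commutator.} We may insert $\Gamma=\Mo_{2\lambda_j}P_{>\lambda_j}$ in place of $P_{>\lambda_j}$. The symbol of $\Gamma$ is Lipschitz, and $|\sigma|+1\lesssim|\xi|/\lambda_j$ on its support. Write $\nabla=Z-(x/t)\Pt$, commute $x/t$ with $\Gamma$, and use $c'\ll\lambda_j$. For $W$ supported in $\mathrm{supp}\,\psi_j$ we obtain
\[
\nr{\partial\Gamma W}_2\lesssim\nr{ZW}_2+\tau_0^{-1}\nr{\partial W}_2.
\]
Take $W=u\,\partial\psi_j$. By \eqref{hyp}, the squares of the norms $\nr{\Gamma[\Box,\psi_j]u}_{L^1L^2}$ add up to $O(\eta)$ over the cells. As $k$ is bounded, \eqref{Kato} bounds this contribution by $\eta^{1/2}$, up to the usual loss.

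\emph{Distant times.} Let $\beta$ be a Schwartz function with compactly supported spectrum and $\beta(0)=1$. Consider the source $\psi_jf(u)$ with the kernel $k(t)(1-\beta(t/L_j))$. This kernel has bounded variation. The partial Duhamel integrals of the full source, and those of the commutator, are bounded in $H^1$. So this contribution is bounded in $L^\infty H^1$.

Since $\psi_jf(u)$ is bounded in $L^\infty L^1$, the frequencies below $\Lambda$ are $O(\Lambda^CL_j^{-1/2})$ in $L^\infty$. Hence the contribution is $O(L_j^{-\delta})$ in $L^\infty L^r$. There are at most $T_j^C$ balls in $\cQ_j$. For large $C_2$ the contribution to $y_j$ is thus $O(\eta)$.

\emph{Nearby times.} There remains the source $\sum_B\psi_j\chi_Bf(u)$ with the kernel $k(t)\beta(t/L_j)$. Only the balls $B$ within distance $L_j^2$ of some $10Q$, $Q\in\cQ_j$, matter. Each of them meets a ball of $\cQ_{j+1}$, because $T(X)$ is Lipschitz.

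The Fourier transform of the kernel is supported in $|\sigma|\le3\lambda_j$, and its $L^1$ norm is $O(\log L_j)$. So the operator sees only the frequencies with $|\sigma+\bra\xi|\le3\lambda_j$ and $|\xi|\ge\lambda_j$. These are at distance more than $100\epsilon_{j+1}$ from the lattice of $B$. We may therefore replace $f(u)$ on $B$ by $(1-P_{10\epsilon_{j+1}})f(\su)$.

Group these sources according to a ball of $\cQ_{j+1}$ that they meet. By \eqref{source}, \eqref{e} and \eqref{abz}, the $\ell^2$ sum of the $L^{r'}$ norms of the groups is $\la\eta^{\delta_2}(y_{j+1}+\eta_*^{1/2})$. Fourier inversion writes the kernel as a superposition of $e^{i\sigma t}e^{-i\sigma s}$. For each $\sigma$ we apply first the dual of the $L^r$ part of \eqref{Kato}, and then \eqref{Kato} itself. This proves \eqref{loop}.

By \eqref{fast} and Proposition \ref{prop:count}(2), $y_J\la\eta^{-\delta_2}$. Iterating \eqref{loop}, we conclude that $y_1\la\eta_*^{1/2}$.

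(Step 4) Let $B$ have radius less than $T_0$ and meet its cell. Then $B$ meets a ball of $\cQ_1$. Indeed, either $T(X)<T_0$ at its center, or $\tau_0\sqrt\eta<T_0$, in which case $\tau_0<T_0^2$. We apply Proposition \ref{prop:cold} with $\ell=1$ and sum over these balls.

The first terms are controlled by \eqref{e}. For the second terms, H\"older's inequality and \eqref{abz} give
\[
\sum_B\sa_B\sz_B^{4-p}\sbb_B^{p-2}\la\Big(\sum_Q\sz_Q^2\Big)^{(4-p)/2}\Big(\sum_Q\sbb_Q^2\Big)^{(p-2)/2}\la\eta^{\delta_2(p-2)}\eta_*.
\]
For the third terms we use $\Pi_B\la\sqrt\eta$ and $\sum\mathsf j_B(1)\lesssim\eta_*$. If $\gamma_0$ is small, the total is $O(\eta^\delta\eta_*)$.
\end{proof}

\section{Proof of the main theorem}
Put
\[
\mathsf h=\tfrac12\nr{v'-\tilde v}^2+K+V,\qquad K_0=\bra{(\Omega-1)v,v}.
\]
The quantity $\mathsf h$ is the energy minus the number of particles. The next proposition takes the place of the pseudo-conformal law.

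\begin{prop}\label{prop:pc}
Under the hypotheses of Lemma \ref{lem:main},
\begin{align}\label{pc1}
\Big|\int\Big(\frac w\tau(2K+\alpha V)-w'\mathsf h\Big)d\tau\Big|\lesssim\eta^\delta\eta_*.
\end{align}
If $w=w_0(\tau/\tau_0)\ge0$, then
\begin{align}\label{pc2}
\int w\,\mathsf h\,d\tau\le\int w\,(2K-K_0+V)\,d\tau+C\tau_0\eta^{1+\delta}.
\end{align}
\end{prop}
\begin{proof}
For $\tau'\sim\tau_0$ put $\Omega_1=\Omega(\tau')$. By \eqref{eq:v} and the Sobolev inequality on the hyperboloid,
\begin{align}\label{frozen}
\nr{\Omega_1^{-1}(\partial_\tau^2+\Omega_1^2)v(\tau)}\lesssim V^{p/r}+\frac{|\tau-\tau'|}{\tau_0}K^{1/2}\qquad(\tau\sim\tau_0).
\end{align}
By Lemma \ref{lem:main}, $V^{2p/r}\lesssim\eta^\delta V$ on $[\tau_0/2,8\tau_0]$.

Multiply \eqref{eq:v} by $w(v'-\tilde v)$ and integrate. The integral in \eqref{pc1} then equals $\cN(w)$ plus constant multiples of
\[
\int w\bra{v,\tilde v},\quad\int w\bra{v',\tilde v'},\quad\int w\tau^{-2}\bra{Av,\tilde v},\quad\int w'\big(\nr v^2-\nr{\tilde v}^2\big).
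\]
Up to errors $O(\tau_0^{-N})$, the weights have spectrum in $[-10^{-9},10^{-9}]$. The first three terms are commutators of a weight with $\mathsf s(-i\partial_\tau)$. Since $\mathsf s=\pm1$ outside $[-1/2,1/2]$, we may replace $v$ in all four terms by $\mathsf Pv$. Here $\mathsf P$ is a smooth cutoff to $\tau$-frequencies at most $3/4$, equal to $1$ up to $2/3$.

On these frequencies $\partial_\tau^2+\Omega_1^2$ is elliptic. Thus \eqref{frozen} gives
\[
\nr{\Omega_1\mathsf Pv(\tau')}+\nr{\mathsf Pv'(\tau')}\lesssim\int\bra{\tau-\tau'}^{-10}V^{p/r}d\tau+\tau_0^{-1}.
\]
Since $|w'|+|w|/\tau_0\lesssim\bra{\tau-\tau_1}^{-10}+\tau_0^{-1}$, the four terms are $O(\eta^\delta\eta_*)$. Lemma \ref{lem:main} now gives \eqref{pc1}.

For \eqref{pc2}, take a partition $\sum\chi_k^2=1$ at scale $\tau_0^{2/3}$, and freeze $w$ and $\Omega$ on each piece. For $\Omega_1\ge1$,
\[
|\sigma-\mathsf s(\sigma)|\le\Omega_1-1+C\,|\sigma^2-\Omega_1^2|/\Omega_1.
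\]
Apply this to $\chi_kv$ by the spectral theorem, and use \eqref{frozen}. The squares of the errors, including the commutators with $\chi_k$, have total
\[
O\Big(\int_{\tau_0/2}^{8\tau_0}\big(V^{2p/r}+\tau_0^{-2/3}K+\tau_0^{-4/3}\big)d\tau\Big)=O(\tau_0\eta^{1+\delta}).
\]
By the Cauchy-Schwarz inequality,
\[
\int w\nr{v'-\tilde v}^2\le\int w\nr{(\Omega-1)v}^2+C\tau_0\eta^{1+\delta}.
\]
Finally, $\frac12\nr{(\Omega-1)v}^2=K-K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By time reversal it suffices to consider $t\to+\infty$.

(Step 1) For a large absolute constant $C_3$, put
\[
\eta_n=2^{-n}\Big(1+\int_{2^n/C_3}^{C_32^n}(K+V)\,d\tau\Big).
\]
By \eqref{E}, $\eta_n\to0$. Let $\tau_0\sim2^n$. Use \eqref{pc1} with $w_0\ge0$ and $w_0(\tau/\tau_0)=1$ near $\tau_1$, and bound the term with $w_0'$ by \eqref{pc2}. Since $\mathsf h\ge K+V$, we get
\[
\int_{\tau_1}^{\tau_1+1}(K+V)\lesssim\eta_n+\eta_n^\delta\eta_*.
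\]
We start from $\eta_*\lesssim1$ and iterate about $1/\delta$ times on shrinking intervals. This shows that $\eta_*\lesssim\eta_n$. So the error in \eqref{pc1} is $O(\eta_n^{1+\delta})$.

Let $0<\beta\le1$ and $\tau_3\gg\tau_2\gg1$. Take $w=\tau^\beta(1+\tau/\tau_3)^{-3}$, cut off smoothly below $\tau_2$. Decompose $w$ dyadically, sum \eqref{pc1}, and apply \eqref{pc2} to $\beta w/\tau$. The result is
\begin{multline*}
\int\frac w\tau\big(2(1-\beta)K+(\alpha-\beta)V+\beta K_0\big)d\tau+\int_{\tau_3}^{2\tau_3}\frac w\tau\,\mathsf h\,d\tau\\
\le C(\tau_2)+C\sum_{2^n\gtrsim\tau_2}2^{\beta n}(1+2^n/\tau_3)^{-3}\eta_n^{1+\delta}.
\end{multline*}
If $\beta<1$ and $\tau_2$ is large, the sum is absorbed by the left-hand side, apart from a constant. Hence $\eta_n\lesssim2^{-\beta n}$ for every $\beta<1$. The sum is then bounded for $\beta=1$ as well. Since $\alpha>1$, we conclude that
\begin{align}\label{decay}
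\int^\infty(K_0+V)\,d\tau<\infty,\qquad\int_T^{2T}K\,d\tau\lesssim1.
\end{align}
In particular $u\in L^r$.

Free waves with Schwartz data belong to $L^r$, because $\alpha>1$. By Duhamel's formula, $U(-t)\D u(t)$ therefore converges weakly in $\mh^1$ to some $\Phi_+$. Let $u_+$ be the free wave with data $\Phi_+$.

(Step 2) We adapt the argument of \cite{TY}. The function $\Psi=e^{i\tau}(v+iv')$ is bounded in $L^2(\mathbb H^3)$, and
\[
\Psi'=-ie^{i\tau}\big(\tau^{-2}Av+\tau^{-\alpha}f(v)\big).
\]
By \eqref{decay}, $\Psi$ has a weak limit $\Psi_+$, and
\[
|\bra{\Psi_+-\Psi(T),\phi}|\lesssim T^{-1/2}\nr{A^{1/2}\phi}+T^{(1-\alpha)/r}\nr\phi_{L^r}.
\]
Take $\phi=\Omega(T)^{-2}v(T)$. Then
\[
\nr{\phi-v(T)}^2+T^{-2}\nr{A^{1/2}\phi}^2\lesssim K_0(T),\qquad\nr\phi_{L^r}^r\lesssim T^\alpha V(T).
\]
With $v_+=\Re(e^{-i\tau}\Psi_+)$, and using also $v-v_+\rightharpoonup0$, we get
\[
\nr{v(T)-v_+(T)}^2\lesssim(TK_0(T))^{1/2}+(TV(T))^{1/r}+o(1).
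\]
By \eqref{decay}, the mean of the right-hand side over $[T,2T]$ tends to $0$.

For $\phi\in C_c^\infty(\mathbb H^3)$, the stationary phase method \cite[Chapter 7]{Ho} provides a free wave $\zeta$ with $\zeta(t)-\tau^{-3/2}\Re(e^{-i\tau}\phi)\to0$ in $L^2(\R^3)$. Put $d=u-\zeta$. Then
\[
\limsup_{T\to\infty}\frac1T\int_T^{2T}\nr{d(t)}_{L^2}^2\,dt\lesssim\nr{\Psi_+-\phi}^2.
\]
Differentiating $\bra{\omega^{-2}d,\Pt d}$ shows that the mean of $\nr{\D d}_{\mh^0}^2$ obeys the same bound. By weak lower semicontinuity, so does the constant $\nr{\D(u_+-\zeta)}_{\mh^0}^2$. Letting $\phi\to\Psi_+$, we obtain
\begin{align}\label{L2}
\frac1T\int_T^{2T}\nr{u(t)-u_+(t)}_{L^2}^2\,dt\to0.
\end{align}

(Step 3) It remains to show that the conserved energy $\mathcal E$ of $u$ is at most $\frac12\nr{\Phi_+}_{\mh^1}^2$. Indeed, $\nr{\D u(t)}_{\mh^1}^2\le2\mathcal E$, so the weak convergence is then strong.

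Let $\psi_\Lambda$ be a smooth function of $\Lambda(1-|x|/t)$ which vanishes when this variable is below $1$ and equals $1$ when it is above $2$. Let $\mathcal E(T,\Lambda)$ be a smooth mean over $t\sim T$ of $\int\psi_\Lambda\Theta^{00}dx$, where $\Theta$ is the tensor of $u$. By \eqref{decay}, $\int_{t\sim T}|Zu|^2\lesssim\log T$.

First fix $\Lambda$ and put $d=u-u_+$. In the cone, $Zu_+\to0$ in $L^2$, as one sees by density. So $Zd$ tends to $0$ in the mean there. Integrate the identity
\[
\tfrac12\Box d^2=(\Pt d)^2-|\nabla d|^2-d^2-d\,f(u)
\]
against a cutoff supported in the interior of the cone. With \eqref{L2}, this shows that $(1-|x|^2/t^2)(\Pt d)^2$ tends to $0$ in the mean on the support of $\psi_\Lambda$. Hence so does the energy of $d$, and
\[
\limsup_{T\to\infty}\mathcal E(T,\Lambda)\le\tfrac12\nr{\Phi_+}_{\mh^1}^2.
\]
Next, the conservation of energy gives
\[
\frac d{dt}\int\psi_\Lambda\Theta^{00}dx=\int\nabla\psi_\Lambda\cdot\Big(-\Pt u\,Zu+\frac xt\,\mathcal L\Big)dx.
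\]
By \eqref{Lag} and \eqref{decay}, $|\mathcal E(2T,\Lambda)-\mathcal E(T,\Lambda)|\lesssim\Lambda^CT^{-1/3}$. Sum this over dyadic multiples of $T$, and take $\Lambda=T^{\delta_3}$ with a small absolute $\delta_3>0$. We obtain
\[
\mathcal E(T,T^{\delta_3})\le\tfrac12\nr{\Phi_+}_{\mh^1}^2+o(1).
\]

Finally we show that the energy outside this region tends to $0$ in the mean. There $\tau\lesssim T\Lambda^{-1/2}$, so the mean of $\int u^2dx$ over the region is $O(\Lambda^{-1/2})$ by \eqref{E}. Consequently $\nabla P_{\le\lambda}u$ tends to $0$ there for $\lambda=\Lambda^{1/8}$.

For the high frequencies, use $u\in L^r$ to divide $\{t\lesssim T\}$ into $O(T^{C\gamma})$ time intervals on which $\nr u_r\le T^{-C_0\gamma}$. On each of them $\nr u_{X^1}\lesssim1$, as in Proposition \ref{prop:good}. By \eqref{St}, $\nr{u(\cdot,\cdot+h)-u}_{L^pL^{2p}}\la|h|^{1/6}$ on each interval. Therefore $\nr{P_{>\lambda}f(u)}_{L^1L^2}\la\lambda^{-1/6}$ on $\{t\lesssim T\}$. If $\gamma_0$ is small, Duhamel's formula shows that $\nr{P_{>\lambda}\D u(t)}_{\mh^1}\to0$ for $t\sim T$.

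Thus $u$, $\nabla u$ and $F(u)$ carry no energy outside in the limit. By \eqref{Lag}, neither does $\Pt u$. So $\mathcal E\le\frac12\nr{\Phi_+}_{\mh^1}^2$, and the theorem holds with $p_0=7/3-\gamma_0$.
\end{proof}

\end{document}
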